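\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ext}[1]{{\textstyle\bigwedge^{#1}}}

\title{The endpoint Fourier-Brascamp-Lieb inequality for real-analytic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A product of Fourier extension operators attached to small pieces of real-analytic submanifolds of $\R^n$ is shown to satisfy the scale-invariant Brascamp-Lieb estimate, with no $\epsilon$ or logarithmic loss, exactly when the tangent spaces form a finite Brascamp-Lieb datum. Nothing is assumed about dimensions, curvature, or critical subspaces. The proof pairs a positive, nearly conserved stress tensor with a convex solution of the Monge-Amp\`ere equation. Each degeneration of that solution yields new conservation laws, and after boundedly many degenerations the problem splits into two problems of lower dimension. Applications include endpoint multilinear restriction estimates for transversal analytic submanifolds of arbitrary codimensions.
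\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Let $L_j:\R^n\to\R^{n_j}$ be linear surjections and let $p_j>0$ for $j=1,\ldots,m$. By a theorem of Bennett, Carbery, Christ, and Tao \cite{BCCT}, the Brascamp-Lieb inequality
\begin{equation}\label{BL}
\int_{\R^n}\prod_{j=1}^m (g_j\circ L_j)^{p_j}\le C\prod_{j=1}^m\Big(\int g_j\Big)^{p_j},\qquad g_j\ge 0,
\end{equation}
holds with $C<\infty$ precisely when
\begin{gather}
n=\sum_j p_jn_j,\label{scaling}\\
\dim V\le\sum_jp_j\dim L_jV\quad\text{for every subspace }V\subset\R^n.\label{dimension}
\end{gather}
The inequality survives without loss when $g_j\circ L_j$ is replaced by other positive quantities. Examples are compositions with nonlinear maps \cite{BBBCF} and sums over neighborhoods of planes or varieties \cite{Guth,Zhang}. For algebraic Radon-like averages, Gressman \cite{Gressman} found a necessary and sufficient testing condition over unimodular frames.

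Much of this theory was motivated by an oscillatory version of \eqref{BL}. Suppose that $\Sigma_j$ is an immersion of a neighborhood of $0\in\R^{n_j}$ into $\R^n$, and set
\[
E_jf(x):=\int e^{ix\cdot\Sigma_j(t)}f(t)\,dt,\qquad L_j:=(D\Sigma_j(0))^T.
\]
The Fourier-Brascamp-Lieb inequality is
\begin{equation}\label{FBL}
\int_{\R^n}\prod_{j=1}^m|E_jf_j|^{2p_j}\le C\prod_{j=1}^m\|f_j\|_{L^2}^{2p_j}.
\end{equation}
For linear $\Sigma_j$ it is equivalent to \eqref{BL} by Plancherel's theorem. For $n$ transversal hypersurfaces and $p_j=1/(n-1)$ it is the endpoint of the multilinear restriction conjecture. Bennett, Carbery, and Tao \cite{BCT} proved that case on balls of radius $R$ with a loss of $R^\epsilon$. Bennett, Bez, Flock, and Lee \cite{BBFL} did the same for every datum satisfying \eqref{scaling} and \eqref{dimension}. The endpoint Kakeya inequalities of Guth \cite{Guth} and Zhang \cite{Zhang} reduce the loss to a power of $\log R$. For hypersurfaces, Bourgain and Guth \cite{BG} and Tao \cite{Tao} removed the loss at larger exponents, and \cite{Tao} records the endpoint as open for $n\ge3$.

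The following theorem removes the loss for all data in the real-analytic category.

\begin{theorem}\label{main}
Suppose that $\Sigma_1,\ldots,\Sigma_m$ are real-analytic and that \eqref{scaling} holds. The following are equivalent.
\begin{enumerate}
\item There are $\varepsilon>0$ and $C<\infty$ such that \eqref{FBL} holds for all $f_j\in L^2(\R^{n_j})$ supported in $\{|t|\le\varepsilon\}$.
\item The maps $L_j$ satisfy \eqref{dimension}.
\end{enumerate}
\end{theorem}

The proof is an induction on $n$ which requires a vector-valued statement. An \emph{analytic family} is a real-analytic map $\Sigma(t,\sigma)$ into $\R^n$, defined near $(0,0)$, with $D_t\Sigma(0,0)$ injective. The variable $t$ and the parameter $\sigma$ may have any dimensions, including zero. An \emph{input of radius $\varepsilon$} consists of a $\sigma$-finite measure space $\Theta$, a measurable map $\theta\mapsto\sigma(\theta)$ with $|\sigma(\theta)|\le\varepsilon$, and a function $f(t,\theta)\in L^2(dt\,d\theta)$ vanishing for $|t|>\varepsilon$. Its extension is the $L^2(\Theta)$-valued function
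\[
Ef(x)(\theta):=\int e^{ix\cdot\Sigma(t,\sigma(\theta))}f(t,\theta)\,dt,
\]
and $|Ef(x)|$ denotes the norm in $L^2(\Theta)$.

\begin{theorem}\label{families}
Let $\Sigma_1,\ldots,\Sigma_m$ be analytic families for which the maps $L_j:=(D_t\Sigma_j(0,0))^T$ satisfy \eqref{scaling} and \eqref{dimension}. Then there are $\varepsilon>0$ and $C<\infty$ such that \eqref{FBL} holds for all inputs of radius $\varepsilon$.
\end{theorem}

The logarithm in the known estimates comes from an induction on scales which pays a constant at each of $\log\log R$ steps. Three ideas are used here to avoid that cost.

First, the frames which \cite{Gressman} obtains from Guth's visibility lemma are replaced by the Hessian of a convex solution $w$ of a Monge-Amp\`ere equation. The Hessian is paired with a positive tensor built from $E_jf_j$. This pairing is almost unchanged when $w$ is mollified, so one can pass between scales with constant $1+o(1)$, provided the Hessian is not too eccentric.

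Second, an eccentric Hessian either gives a power gain or singles out a nearly critical subspace $V$. In the latter case the frequencies lie close to the locus on which the normal spaces meet $V$ in the largest possible dimension. In the linear theory one would now slice parallel to $V$. That step is not directly available, because the locus can be singular and its projection to $V$ can have several sheets.

Third, a function which vanishes on the frequency support supplies additional conserved directions. These are added to the tensor and the argument is restarted. A further degeneration then forces derivatives of that function to vanish as well. After a bounded number of restarts, the Noetherian property shows that the relevant frequencies lie near a smooth submanifold which can be sliced exactly.

Pairing Brenier's map with a positive divergence-free tensor is an idea of Serre \cite{Serre}. Positive tensors and Monge-Amp\`ere potentials also appear in Wang's account \cite{Wang} of the recent proof of the local smoothing conjecture. Lemma \ref{compare} adapts the Chern-Levine-Nirenberg inequality \cite{CLN}. Factorization through critical subspaces comes from \cite{CLL,BCCT}, the compactness argument in Proposition \ref{frames}(a) from \cite{BBFL}, and the random grids from \cite{NTV}.

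Analyticity is needed only for Lemma \ref{noether}, but it is essential there. The case of arbitrary $C^\infty$ submanifolds is not settled by this paper, and the constants obtained are not explicit.

\subsection{Notation}

Set $P:=\sum_jp_j$, $k_j:=n-n_j$, and $N_j:=\ker L_j$. Conditions \eqref{scaling} and \eqref{dimension} say that
\begin{equation}\label{kernel}
\sum_jp_j\dim(V\cap N_j)\le(P-1)\dim V
\end{equation}
for all $V$, with equality for $V=\R^n$. A subspace giving equality is called \emph{critical}.

Cubes are axis-parallel, and $cQ$ is the concentric dilate of $Q$. For a nonnegative function $\rho$, the symbols $\rho(Q)$ and $\ang{\rho}_Q$ denote its integral and its average over $Q$. Two weights are used:
\[
\beta(x):=(1+|x|)^{-n-1},\qquad \gamma_R(x):=R^{-n}(1+|x|/R)^{-10n}.
\]
A \emph{frame} $O=(e_1,\ldots,e_n)$ is an orthonormal basis. For $I\subset\{1,\ldots,n\}$, $e_I$ is the corresponding wedge product, and $\omega_I:=\ang{\omega,e_I}$ for a multivector $\omega$. Contraction with a vector $v$ is written $\iota_v$. The index $j$ is dropped when only one family is under discussion. Implicit constants may depend on the families and exponents, but never on inputs, scales, frames, or the constraint systems defined below.

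\subsection{Organization of the paper}

Section \ref{basic} constructs the stress tensors and proves the basic inequalities relating them to convex functions. Section \ref{constraints} states and proves Theorem \ref{constrained}, a local inequality in which the frequencies are constrained, and deduces Theorem \ref{families}. Section \ref{applications} contains applications, and Section \ref{necessity} proves the necessity part of Theorem \ref{main}. The appendix collects the facts used about analytic and convex functions.

\section{Basic computations and convex potentials}\label{basic}

Throughout Sections \ref{basic} and \ref{constraints}, the families and exponents of Theorem \ref{families} are fixed, and that theorem is assumed in dimensions $1,\ldots,n-1$. If $P=1$, then every $n_j$ equals $n$ and the theorem follows from the H\"older and Plancherel inequalities. So assume $P>1$.

Translating $\Sigma_j(\cdot,\sigma)$ does not change $|E_jf|$. After a translation and a reparametrization, it may therefore be assumed that $\Sigma_j(0,\sigma)=0$ and that $t$ is the orthogonal projection of $\Sigma_j(t,\sigma)$ onto $N_j^\perp$. Let $\omega_j(t,\sigma)\in\ext{k_j}\R^n$ be an analytic unit multivector spanning the normal space, and put $\omega_j^0:=\omega_j(0,0)$.

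\subsection{Initial computations regarding frames}

\begin{proposition}\label{frames}
There are $\varepsilon>0$, an integer $r$, and finitely many compact sets $\U$ covering the space of frames, each equipped with index sets $I_1,\ldots,I_m$ of sizes $k_1,\ldots,k_m$, such that the following holds. Put
\[
d_i:=(P-1)i-\sum_jp_j\,\#(I_j\cap[1,i]),
\]
and suppose $O\in\U$ and $|\sigma|\le\varepsilon$.
\begin{enumerate}
\item[(a)] All $d_i$ are nonnegative and $d_0=d_n=0$. For $|t|\le2\varepsilon$ one has $|\Sigma_j(t,\sigma)|\le\frac32|t|$ and $|(\omega_j)_{I_j}|\gtrsim1$. In the coordinates of $O$, this part of $\Sigma_j$ lies in an analytic graph $\xi_{I_j}=\Gamma_j(\xi_{I_j^c})$ over $\{|\xi_{I_j^c}|\le4\varepsilon\}$.
\item[(b)] Suppose $0<i<n$ and $d_i=0$. Separate the indices at most $i$ from the others, writing $\xi_{I_j^c}=(\eta,\zeta)$ and $\Gamma_j=(g,g')$. Then each component of $g$ satisfies
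\begin{equation}\label{ideal}
g(\eta,\zeta)-g(\eta,0)=\sum_{1\le|\alpha|\le r+1}c_\alpha(\eta,\zeta)\,\partial_\zeta^\alpha g(\eta,\zeta).
\end{equation}
All derivatives of $\Gamma_j$ and $c_\alpha$ are bounded uniformly in $O$ and $\sigma$.
\item[(c)] For $i$ as in (b), inequality \eqref{FBL} holds with a uniform constant for the graphs of the flattened maps
\[
\Gamma_j^\flat(\eta,\zeta):=(g(\eta,0),g'(\eta,\zeta))
\]
and all inputs with $|\sigma(\theta)|\le\varepsilon$ that are supported in $|(\eta,\zeta)|\le4\varepsilon$.
\end{enumerate}
\end{proposition}

A triple $(\U,O,i)$ as in (b) will be called a \emph{splitting}. There are none when $n=1$.

\begin{proof}
Fix a frame $O_0$ and let $V_i$ be the span of its first $i$ vectors. Let $I_j$ be the set of indices at which $\dim(N_j\cap V_i)$ increases. Then $\#(I_j\cap[1,i])=\dim(N_j\cap V_i)$, so the assertions about $d_i$ follow from \eqref{kernel}. An echelon basis of $N_j$ shows that $(\omega_j^0)_{I_j}\ne0$. Hence, for $(\sigma,O)$ near $(0,O_0)$, the submanifold is a graph as in (a), and $\Gamma_j$ is jointly analytic in all variables. Identity \eqref{ideal} holds near the base point by Lemma \ref{noether}.

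Suppose $d_i=0$, so that $V_i$ is critical. The subspaces $N_j\cap V_i$ satisfy \eqref{kernel} in $V_i$, with equality for $V_i$. The subspaces $(N_j+V_i)/V_i$ do the same in $\R^n/V_i$, as one sees by subtracting \eqref{kernel} for $V_i$ from \eqref{kernel} for a subspace containing it.

At the base point, $N_j$ has the basis $e_a-\nabla(\Gamma_j)_a$, $a\in I_j$. An element of $N_j\cap V_i$ is a combination of those basis vectors with $a\le i$, and by counting dimensions all of these lie in $V_i$. Consequently $N_j\cap V_i$ is the normal space at the base point of the analytic family
\[
\eta\mapsto(\eta,g(\eta,0))\in\R^i\quad\text{with parameter }(\sigma,O).
\]
Likewise, the projection of $N_j$ to $V_i^\perp$ is the normal space at the base point of
\[
\zeta\mapsto(\zeta,g'(\eta,\zeta))\in\R^{n-i}\quad\text{with parameter }(\eta,\sigma,O).
\]
The induction hypothesis applies to both collections of families.

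Write $x=(y,z)\in\R^i\times\R^{n-i}$. The extension of $f_j$ from the graph of $\Gamma_j^\flat$ is
\[
\int e^{iy\cdot(\eta,g(\eta,0))}v_j(z;\eta,\theta)\,d\eta,\qquad v_j(z;\eta,\theta):=\int e^{iz\cdot(\zeta,g'(\eta,\zeta))}f_j(\eta,\zeta,\theta)\,d\zeta.
\]
The inequality in $\R^i$ bounds the $y$-integral in \eqref{FBL} by $C\prod_j\|v_j(z)\|_{L^2(d\eta\,d\theta)}^{2p_j}$. The inequality in $\R^{n-i}$, with $(\eta,\theta)$ in the role of $\theta$, bounds the $z$-integral of this product. This proves (c) near the base point.

All conclusions thus hold for $O$ in a compact neighborhood of $O_0$ and all small $\varepsilon$. Take a finite subcover, the largest $r$, and the smallest $\varepsilon$.
\end{proof}

From now on $\varepsilon$ and $r$ are fixed, and all inputs have radius $\varepsilon$.

\subsection{Densities, constraints, and stresses}

The \emph{density} of an input is
\[
\rho[f]:=\beta*|Ef|^2.
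\]
It satisfies
\begin{equation}\label{tempered}
\rho[f](x+y)\le(1+|y|)^{n+1}\rho[f](x).
\end{equation}
Sums of densities are densities, and so are their convolutions with nonnegative integrable functions. To see this, enlarge $\Theta$ and note that translating $Ef$ amounts to modulating $f$.

\begin{proposition}\label{mult}
Let $b(t,\sigma)$ and $b'(t,t',\sigma)$ be smooth for $|t|,|t'|\le2\varepsilon$. Then
\begin{gather*}
|E(bf)|^2+\rho[bf]\lesssim\rho[f],\\
\beta*\Big|\iiint e^{ix\cdot(\Sigma(t)-\Sigma(t'))}b'\,f(t,\theta)\overline{f'(t',\theta)}\,dt\,dt'\,d\theta\Big|\lesssim(\rho[f]\rho[f'])^{1/2}.
\end{gather*}
The constants depend on finitely many derivatives of $b$ and $b'$ in $t$ and $t'$.
\end{proposition}

\begin{proof}
Since $t$ is a linear function of the frequency, $b$ and $b'$ extend to smooth, compactly supported Fourier multipliers on $\R^n$ and $\R^{2n}$. Their kernels are $O(\beta(y))$ and $O(\beta(y)\beta(y'))$, uniformly in $\sigma$. Now use Cauchy-Schwarz and $\beta*\beta\lesssim\beta$.
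\end{proof}

For a function $\varphi$ on $\Sigma(\cdot,\sigma)$, put $\D\varphi:=\nabla\varphi\wedge\omega$. This $(k+1)$-vector does not depend on how $\varphi$ is extended off the submanifold. Applying $\D$ componentwise, define
\[
\Phi_0:=\omega,\qquad\Phi_{s+1}:=\D\Phi_s,\qquad\Phi_s(t,\sigma)\in\mathbb T_s:=(\ext{k+1}\R^n)^{\otimes s}\otimes\ext{k}\R^n.
\]
A \emph{constraint system} $\C$ is a choice of linear subspaces $C_{j,s}\subset\mathbb T_{j,s}$ for $1\le j\le m$ and $0\le s\le r$. Its dimension is the sum of their dimensions. For fixed $j$, the \emph{constraint functions} are $\varphi=\ang{\Phi_s,c}$, where $0\le s\le r$ and $c$ runs through an orthonormal basis of $C_s$. Given an input $f$, set
\[
\rho:=\rho[f],\qquad\rho^\C:=\sum_\varphi\rho[\varphi f].
\]
Smallness of $\rho^\C$ expresses that the frequencies of $Ef$ lie near the common zero set of the constraint functions.

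Let $W$ run through $\omega$ and all of the $k$-vectors $\iota_{e_a}\D\varphi$, $1\le a\le n$. The \emph{stress} is the positive semidefinite symmetric form on $\ext{k}\R^n$ given by
\[
A^\C(x)(v,v):=\sum_W\rho[\ang{W,v}f](x).
\]
It does not depend on the orthonormal bases chosen, and in any frame
\begin{equation}\label{diagonal}
A^\C(e_J,e_J)=\rho[\omega_Jf]+\sum_\varphi\sum_{a\notin J}\rho[(\D\varphi)_{J\cup\{a\}}f].
\end{equation}
For any symmetric form $A$ on $\ext{k}\R^n$, write $A_{a_1\ldots a_k,b_1\ldots b_k}$ for its components, which are alternating in each group of indices.

A collection of pairs $(\rho_j,A_j)$ with $A_j\ge0$ is a \emph{stress system} on $\Omega\subset\R^n$ if the following two conditions hold. First,
\begin{equation}\label{S1}
\tr A_j\lesssim\rho_j\lesssim A_j(e_{I_j},e_{I_j})
\end{equation}
for every $\U$ and $O\in\U$. Second, when $k=k_j\ge1$,
\begin{equation}\label{S2}
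\Big|\sum_a\int(A_j)_{aa_2\ldots a_k,b_1\ldots b_k}\,\partial_aX\Big|\lesssim\|\nabla^2X\|_\infty\,\rho_j(Q)
\end{equation}
for every cube $Q\subset\Omega$ of side at least $1$, every $X\in C_c^\infty(Q)$, and all indices.

\begin{proposition}\label{stress}
If $\C=0$, then $(\rho_j,A_j^\C)$ is a stress system on $\R^n$. For general $\C$, suppose that $\Omega$ has diameter $O(R)$ and that $\rho_j^\C(\Omega)\lesssim R^{-4}$ for each $j$. Then $(\rho_j+1,\,A_j^\C+\omega_j^0\otimes\omega_j^0)$ is a stress system on $\Omega$.
\end{proposition}

\begin{proof}
Condition \eqref{S1} follows from \eqref{diagonal} and Proposition \ref{mult}, the lower bound by taking $b=1/\omega_I$.

Before convolution with $\beta$, the divergence of the term of $A^\C$ belonging to $W$ is the real part of a bilinear expression with symbol $i\,\iota_vW(t)\otimes W(t')$, where $v:=\Sigma(t)-\Sigma(t')$. The chord $v$ is tangent up to second order, so $\iota_v\omega(t)=O(|v|^2)$. Therefore
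\[
\iota_v\D\varphi(t)=(\nabla\varphi(t)\cdot v)\,\omega(t)-\nabla\varphi(t)\wedge\iota_v\omega(t)=(\varphi(t)-\varphi(t'))\,\omega(t)+O(|v|^2).
\]
By Taylor's formula, and because $t-t'$ is linear in $v$, each $O(|v|^2)$ here has the form $\sum_{a,b}v_av_b\,c_{ab}(t,t',\sigma)$ with $c_{ab}$ smooth. Each factor $v_a$ corresponds to an $x$-derivative. Proposition \ref{mult} now shows that every component of the divergence of $A^\C$ equals
\[
\sum_{a,b}\partial_a\partial_bB_{ab}+B,\qquad|B_{ab}|\lesssim\rho,\quad|B|\lesssim(\rho\,\rho^\C)^{1/2}.
\]
This proves \eqref{S2} when $\C=0$. In general $\|X\|_\infty\lesssim R^2\|\nabla^2X\|_\infty$, so
\[
\int|BX|\lesssim R^2\|\nabla^2X\|_\infty\,\rho(Q)^{1/2}\rho^\C(\Omega)^{1/2}\lesssim\|\nabla^2X\|_\infty\,(\rho+1)(Q).
\]
The added constant form has zero divergence.
\end{proof}

\subsection{Convex potentials and Lemma \ref{compare}}

For symmetric matrices $H_1,\ldots,H_k$, define
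\[
A[H_1,\ldots,H_k]:=\frac1{k!}\sum A_{a_1\ldots a_k,b_1\ldots b_k}(H_1)_{a_1b_1}\cdots(H_k)_{a_kb_k},
\]
and put $A[H]:=A[H,\ldots,H]$. When $k=0$, $A[H]$ is the scalar $A$. The expression is symmetric in its arguments. If $A\ge0$, it is nonnegative on positive semidefinite matrices, as is seen by testing on matrices of rank one. In particular $A[H]$ is monotone in $H\ge0$. If $H$ has eigenframe $(e_i)$ and eigenvalues $h_i$, then
\begin{equation}\label{eigen}
A[H]=\sum_Jh_J\,A(e_J,e_J),\qquad h_J:=\prod_{i\in J}h_i.
\end{equation}

The next lemma replaces the visibility lemma. Part (b), which has no multiplicative constant in its main term, is what prevents losses from accumulating.

\begin{lemma}\label{compare}
Let $(\rho,A)$ belong to a stress system on $\Omega$. Let $Q$ be a cube of side $L\ge1$ with $2Q\subset\Omega$, and let $L^{1-1/(10n)}\le\ell\le L$. Suppose $w,w'$ are smooth convex functions on $2Q$ whose derivatives of order $a\le4$ are $O(hL^2\ell^{-a})$.
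\begin{enumerate}
\item[(a)] $\int_{\frac32Q}A[\nabla^2w]\lesssim h^k\rho(2Q)$.
\item[(b)] Suppose $|w-w'|\le\tau hL^2$. Let $1\le\mu\le L/\ell$, and let $\chi\in C_c^\infty(Q)$ satisfy $|\nabla^a\chi|\lesssim(\mu/L)^a$ for $a\le3$. Then
\[
\Big|\int\chi A[\nabla^2w]-\int\chi A[\nabla^2w']\Big|\lesssim(\mu^2\tau+L^{-1/2})\,h^k\rho(2Q).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $k\ge1$, the other case being trivial. Let each of $H_2,\ldots,H_k$ be one of $\nabla^2w$, $\nabla^2w'$, and $h\,\mathrm{Id}$. Define a symmetric matrix field $S\ge0$ by $\tr(SH)=A[H,H_2,\ldots,H_k]$.

Let $v$ be $w$, $w'$, or $w-w'$. Let $\chi$ be as in (b), except that it may be supported in $2Q$, and put $X:=\chi\nabla v-v\nabla\chi$. By the symmetry of $S$,
\[
\sum_{a,b}S_{ab}\,\partial_aX_b=\chi\tr(S\nabla^2v)-v\tr(S\nabla^2\chi).
\]
Since $A$ is alternating and each $H_i$ is a Hessian, the left side also equals
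\[
\frac1{k!}\sum A_{aa_2\ldots a_k,bb_2\ldots b_k}\,\partial_a\big(X_b(H_2)_{a_2b_2}\cdots(H_k)_{a_kb_k}\big).
\]
The second derivatives of the product in parentheses are $O(h^kL^{-1}(L/\ell)^{2k+1})$, which is $O(h^kL^{-1/2})$. Moreover $|\tr(S\nabla^2\chi)|\lesssim(\mu/L)^2\tr S$. So \eqref{S2} gives
\begin{equation}\label{parts}
\begin{split}
\Big|\int\chi A[\nabla^2v,H_2,\ldots,H_k]\Big|\lesssim{}&\frac{\mu^2\|v\|_\infty}{hL^2}\int_{\operatorname{supp}\chi}A[h\,\mathrm{Id},H_2,\ldots,H_k]\\
&+h^kL^{-1/2}\rho(2Q).
\end{split}
\end{equation}

Apply \eqref{parts} at most $k$ times with $\mu=1$, using nested nonnegative cutoffs between $\frac32Q$ and $2Q$. Each application replaces one Hessian by $h\,\mathrm{Id}$. Since $A[\mathrm{Id}]=\tr A\lesssim\rho$, this yields
\[
\int_{\frac32Q}A[H_1,\ldots,H_k]\lesssim h^k\rho(2Q)
\]
whenever each $H_i$ is one of the three matrices above. This contains (a). For (b), write $A[\nabla^2w]-A[\nabla^2w']$ as a telescoping sum of $k$ terms $A[\nabla^2(w-w'),H_2,\ldots,H_k]$. Then apply \eqref{parts} and the bound just proved.
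\end{proof}

Now let $w$ be any convex function on $\R^n$, so that $\nabla^2w$ is a positive semidefinite matrix-valued measure. Fix an even mollifier which is nonnegative, supported in $[-7,7]^n$, and positive on $[-6,6]^n$. Let $w_\ell$ be the mollification of $w$ at scale $\ell$. Given a stress system and a cube $Q$, define
\begin{gather*}
H_Q:=|Q|^{-1}\nabla^2w(9Q),\\
F(Q):=|Q|\prod_j\ang{\rho_j}_{3Q}^{p_j},\qquad G(Q):=\prod_j\Big(\int_{3Q}A_j[H_Q]\Big)^{p_j/P}.
\end{gather*}

If $Q$ has side $\ell$, then $\nabla^2w_\ell\gtrsim H_Q$ on $3Q$. Suppose that $Q'$ runs through disjoint cubes of side $\ell$, and that $\chi\ge0$ equals $1$ on every $3Q'$. Monotonicity, bounded overlap, and H\"older's inequality give
\begin{equation}\label{extract}
\sum_{Q'}G(Q')\lesssim\prod_j\Big(\int\chi A_j[\nabla^2w_\ell]\Big)^{p_j/P}.
\end{equation}

To bound $G$ from below, suppose $H_Q$ has eigenvalues $0<h_1\le\cdots\le h_n$, and choose $\U$ containing its eigenframe. By \eqref{eigen} and \eqref{S1},
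\begin{equation}\label{factor}
\int_{3Q}A_j[H_Q]\gtrsim h_{I_j}\,\rho_j(3Q).
\end{equation}
Summation by parts shows that $\prod_jh_{I_j}^{p_j}=(\det H_Q)^{P-1}\prod_{i<n}(h_{i+1}/h_i)^{d_i}$. Hence
\begin{equation}\label{lower}
G(Q)\gtrsim\big(|Q|\det H_Q\big)^{1-1/P}F(Q)^{1/P}\prod_{i<n}(h_{i+1}/h_i)^{d_i/P},
\end{equation}
and the last product is at least $1$.

These inequalities already give a version of the known logarithmic estimate.

\begin{lemma}\label{crude}
Let $\rho_j$ be densities of inputs, and let $Q$ be a cube whose side $L$ is a power of two.
\begin{enumerate}
\item[(a)] If $Q$ is partitioned into cubes $Q'$ of side $\ell$, where $L^{1-1/(10n)}\le\ell\le L/4$, then
\[
\sum_{Q'}|Q'|\prod_j\ang{\rho_j}_{3Q'}^{p_j}\lesssim|Q|\prod_j\ang{\rho_j}_{2Q}^{p_j}.
\]
\item[(b)] Suppose $2\le\ell\le L$ and $\rho_j(x)\lesssim\rho_j(x')$ whenever $|x-x'|\le\ell$. (By \eqref{tempered}, this always holds for $\ell=2$.) Then
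\[
\int_Q\prod_j\rho_j^{p_j}\lesssim\Big(\frac{\log L}{\log\ell}\Big)^{C}|Q|\prod_j\ang{\rho_j}_{2Q}^{p_j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The densities may be assumed nonzero, hence positive. Use the stress system with $\C=0$, and put $Z:=\sum_{Q'}F(Q')$. Let $\psi$ be constant on each $Q'$, with $\psi(Q')=|Q|F(Q')/Z$. Lemma \ref{convex}(a) provides a convex $w$ with $|\nabla w|\lesssim L$ and $|Q'|\det H_{Q'}\ge\psi(Q')$. By \eqref{lower}, \eqref{extract}, and Lemma \ref{compare}(a) with $h=1$,
\[
|Q|^{1-1/P}Z^{1/P}=\sum_{Q'}\psi(Q')^{1-1/P}F(Q')^{1/P}\lesssim\sum_{Q'}G(Q')\lesssim\prod_j\rho_j(2Q)^{p_j/P}.
\]
This is (a). After $O(1+\log(\log L/\log\ell))$ applications of (a), the cubes have side $O(\ell)$. The densities are essentially constant on the triples of such cubes, and (b) follows.
\end{proof}

\section{Brascamp-Lieb inequalities with constraints}\label{constraints}

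\subsection{Statement of Theorem \ref{constrained} and the flat case}

Put $M:=2n+4$.

\begin{theorem}\label{constrained}
For every constraint system $\C$, all inputs $f_j$, and every cube $Q$ with center $x_0$ and side $R\in\{1,2,4,\ldots\}$,
\begin{equation}\label{IC}
\int_Q\prod_j\rho_j^{p_j}\lesssim R^n\prod_j\Big[\big(\rho_j+R^M\rho_j^\C\big)*\gamma_R(x_0)\Big]^{p_j}.
\end{equation}
\end{theorem}

The case of interest is $\C=0$. The inequality becomes weaker as $\C$ grows, and it will be proved by downward induction on $\dim\C$. For bounded $R$ it follows from \eqref{tempered}.

Fix a splitting $(\U,O,i)$. For each $j$, with $I=I_j$, define
\[
\N:=\big\{(I\setminus\{a\})\cup\{l\}\ :\ a\in I,\ l\notin I,\ a\le i<l\big\},\qquad Y_0:=\operatorname{span}\{e_J:J\in\N\}.
\]
Let $Y$ be the span of the $e_{I\cup\{l\}}$ with $l\notin I$ and $l>i$, unless $I\cap[1,i]$ is empty, in which case $Y:=0$. The \emph{flat system} $\C^\flat$ of the splitting is given by $C^\flat_s:=Y^{\otimes s}\otimes Y_0$.

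\begin{lemma}\label{flat}
Inequality \eqref{IC} holds for the flat system of every splitting.
\end{lemma}

\begin{proof}
Use the coordinates of $O$. Since $\omega=\omega_I\bigwedge_{a\in I}(e_a-\nabla\Gamma_a)$, one has
\[
\omega_{(I\setminus\{a\})\cup\{l\}}=\pm\,\omega_I\,\partial_l\Gamma_a,\qquad(\D\varphi)_{I\cup\{l\}}=\pm\,\omega_I\,\partial_l\varphi,
\]
where $\varphi$ is regarded as a function of $\xi_{I^c}=(\eta,\zeta)$. Up to sign, the constraint functions of $\C^\flat$ are therefore
\[
(\omega_I\partial_{\zeta_{l_s}})\cdots(\omega_I\partial_{\zeta_{l_0}})\,g_a,\qquad0\le s\le r.
\]
Because $|\omega_I|\gtrsim1$, induction on $|\alpha|$ expresses each $\partial_\zeta^\alpha g_a$ with $1\le|\alpha|\le r+1$ as a combination of these functions with smooth coefficients. Let
\[
\Delta(\xi):=\xi_I-\Gamma^\flat(\xi_{I^c}).
\]
By \eqref{ideal}, the restriction of each component of $\Delta$ to $\Sigma$ is also such a combination.

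Assume $R\ge2/\varepsilon$. Take a Schwartz function $\phi$ with Fourier support in the unit ball and $|\phi|\ge1$ on $\{|x|\le\sqrt n\}$. Put
\[
u:=Ef,\qquad\phi_R:=\phi((\cdot-x_0)/R),\qquad v:=\phi_Ru.
\]
Then $\hat v$ is supported in $|\xi|\le2\varepsilon$. Let $b$ be the $n$th power of a component of $\Delta$, multiplied by a cutoff which equals $1$ on this ball and is supported in $|\xi|\le3\varepsilon$. Expand $\phi_R(x-y)$ about $x$ to order $n-1$ in
\[
b(D)v(x)=\int\check b(y)\,\phi_R(x-y)\,u(x-y)\,dy.
\]
The polynomial terms are constant multiples of $\partial^\alpha\phi_R\cdot(\partial^\alpha b)(D)u$ with $|\alpha|<n$. Each such $\partial^\alpha b$ is a smooth multiple of a component of $\Delta$, so $|(\partial^\alpha b)(D)u|^2\lesssim\rho^{\C^\flat}$ by Proposition \ref{mult}. The remainder is
\[
O\big(R^{-n}(1+|x-x_0|/R)^{-5n}\rho(x)^{1/2}\big).
\]
Plancherel's theorem now gives
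\begin{equation}\label{moment}
\int(1+R|\Delta(\xi)|)^{2n}|\hat v(\xi)|^2\,d\xi\lesssim R^n\,\big(\rho+R^{2n}\rho^{\C^\flat}\big)*\gamma_R(x_0).
\end{equation}

Foliate frequency space by the translates $\{\Delta=\tau\}$, $\tau\in\R^k$, of the flattened graph. This writes $v=\int e^{ix_I\cdot\tau}u_\tau\,d\tau$, where $u_\tau$ is the extension from the flattened graph of a constant multiple of $\hat v|_{\Delta=\tau}$. On $Q$, Cauchy-Schwarz gives
\[
|u|^2\le|v|^2\lesssim R^{-k}\int(1+R|\tau|)^{2n}|u_\tau|^2\,d\tau.
\]
The right side is the squared modulus of the extension of a single input, indexed by $(\theta,\tau)$. The squared norm of that input is $O(R^{-k})$ times the left side of \eqref{moment}. Since $\prod_jR^{(n-k_j)p_j}=R^n$, Proposition \ref{frames}(c) yields \eqref{IC} with $|E_jf_j|^2$ in place of $\rho_j$ on the left.

Finally, apply this conclusion to the inputs $\beta(y)^{1/2}e^{-iy\cdot\Sigma_j}f_j$, indexed by $(\theta,y)$. The squared moduli of their extensions are the $\rho_j$. Their densities and constraint densities are $\beta*\rho_j\lesssim\rho_j$ and $\beta*\rho_j^{\C^\flat}\lesssim\rho_j^{\C^\flat}$.
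\end{proof}

\subsection{Proof of Theorem \ref{constrained}}

Assume that \eqref{IC} holds, with a uniform constant, for all systems of dimension greater than $\dim\C$. This is vacuous when $\dim\C$ is maximal. Only finitely many dimensions are possible, so it suffices to prove \eqref{IC} for $\C$ with a uniform constant.

By homogeneity, assume that each bracket on the right of \eqref{IC} equals $1$. Let $\Omega$ be the cube of side $10R$ centered at $x_0$. Then
\begin{equation}\label{normal}
\rho_j(\Omega)\lesssim R^n,\qquad\rho_j^\C(\Omega)\lesssim R^{n-M}\le R^{-4}.
\end{equation}
By Proposition \ref{stress}, the pairs
\[
\tilde\rho_j:=\rho_j+1,\qquad\tilde A_j:=A_j^\C+\omega_j^0\otimes\omega_j^0
\]
form a stress system on $\Omega$. The quantities $F$ and $G$ below refer to this system, and the letter $Q$ is now used for cubes of the grids.

\medskip\noindent\textbf{Step 1: Grids.}
Let $\ell_\nu:=2^{m_\nu}$, where $\ell_0=R$ and $m_{\nu+1}:=m_\nu-\lfloor m_\nu/(20n)\rfloor$. Let $\nu_*$ be the first index with $m_{\nu_*}\le m_*$, where $m_*$ is a large constant. It may be assumed that $m_0>m_*$. With $q:=\min_jp_j/P$, put
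\[
\lambda_\nu:=\ell_\nu/\ell_{\nu+1},\qquad\mu_\nu:=\lambda_\nu^{1/4},\qquad\kappa_\nu:=\lambda_\nu^{q/(4n)},\qquad\delta_\nu:=\kappa_\nu^{-1/(2n)}.
\]
The $m_\nu$ with $\nu\le\nu_*$ are distinct integers, so
\begin{equation}\label{sum}
\sum_{\nu\le\nu_*}m_\nu^C\lambda_\nu^{-c}\lesssim_{C,c}1\qquad\text{for all }C,c>0.
\end{equation}

Consider nested grids of cubes of sides $\ell_\nu$, all translated by the same vector. Call a point \emph{good} if, for every $\nu\le\nu_*$, its distance to the boundary of its cube of generation $\nu$ is at least $2\ell_\nu/\mu_\nu$. For a uniformly random translation, a given point fails to be good with probability at most $\sum_\nu4n/\mu_\nu$. This is at most $1/2$ if $m_*$ is large. Fix a translation for which the good points carry at least half of the integral in \eqref{IC}, and write
\[
\J(Q):=\int_{\{x\in Q\,:\,x\text{ good}\}}\prod_j\rho_j^{p_j}.
\]
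It suffices to show that $\J(Q_0)\lesssim|Q_0|$ for each of the $O(1)$ cubes $Q_0$ of generation $0$ that meet the original cube. Fix such a $Q_0$ with $\J(Q_0)>0$.

Only subcubes of $Q_0$ containing a good point will be considered. For each such $Q$ of generation $\nu\le\nu_*$, choose $\chi_Q\in C_c^\infty(Q)$ with $0\le\chi_Q\le1$ and $|\nabla^a\chi_Q|\lesssim(\mu_\nu/\ell_\nu)^a$, equal to $1$ at distance $\ell_\nu/\mu_\nu$ or more from $\partial Q$. Then $\chi_Q=1$ on $3Q'$ for every child $Q'$ of $Q$.

Let $\psi$ be the function on $Q_0$ equal to $|Q_0|\,\J(Q_0)^{-1}\prod_j\rho_j^{p_j}$ at good points and to $0$ elsewhere. The quantity
\[
Z(Q):=\psi(Q)^{1-1/P}\J(Q)^{1/P}
\]
is a constant multiple of $\J(Q)$, hence additive. Since $\psi(Q_0)=|Q_0|$, the goal is to prove
\begin{equation}\label{goal}
Z(Q_0)\lesssim|Q_0|.
\end{equation}

\medskip\noindent\textbf{Step 2: The potential.}
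Call a cube $Q$ of generation $\nu\le\nu_*$ \emph{degenerate} if there is a splitting for which
\begin{equation}\label{degenerate}
\sum_{J\in\N_j}\int_{3Q}A_j^\C(e_J,e_J)\le\delta_\nu\,\tilde\rho_j(3Q)\qquad\text{for every }j.
\end{equation}
Let $\mathcal S$ consist of the maximal cubes among those which are degenerate or have generation $\nu_*$. These cubes cover the good points of $Q_0$.

Let $\psi^*$ be obtained by averaging $\psi$ over each child of a cube in $\mathcal S$. Let $\psi_\nu$ be obtained by averaging $\psi$ over the cubes of generation $\nu$. Both are zero on cubes without good points. Apply Lemma \ref{convex}(a) to
\[
1+\psi^*+\sum_{\nu\le\nu_*}m_\nu^{-2}\psi_\nu,
\]
whose integral over $Q_0$ is $O(|Q_0|)$. The resulting convex function $w$ has $|\nabla w|\lesssim R$, and every $H_Q$ is positive definite. By \eqref{lower},
\begin{align}
\psi(Q')^{1-1/P}F(Q')^{1/P}&\lesssim G(Q')&&\text{if $Q'$ is a child of a cube in $\mathcal S$},\label{sharp}\\
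\psi(Q)^{1-1/P}F(Q)^{1/P}&\lesssim m_\nu^2\,G(Q)&&\text{if $Q$ has generation $\nu\le\nu_*$}.\label{lossy}
\end{align}

Call $Q$ \emph{eccentric} if the ratio of the extreme eigenvalues of $H_Q$ exceeds $\kappa_\nu$. Starting from $Q_0$, subdivide each cube which is neither eccentric nor in $\mathcal S$. The cubes which appear in this process are called \emph{reached}. Those which are subdivided are \emph{active}, and the others are \emph{terminal}. The terminal cubes are disjoint and cover the good points of $Q_0$.

\medskip\noindent\textbf{Step 3: Approximate monotonicity.}
For $Q$ of generation $\nu\le\nu_*$, define
\[
K_j(Q):=\int\chi_Q\tilde A_j[\nabla^2w_{\ell_{\nu+1}}],\qquad T_j(Q):=\|H_Q\|^{k_j}\tilde\rho_j(3Q),
\]
and put $K:=\prod_jK_j^{p_j/P}$ and $T:=\prod_jT_j^{p_j/P}$. Sums over $Q'$ will run over the children of $Q$. By \eqref{extract},
\begin{equation}\label{GK}
\sum_{Q'}G(Q')\lesssim K(Q).
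\end{equation}

By Lemma \ref{convex}(b), after subtracting an affine function one has $|w|+\ell_\nu|\nabla w|\lesssim\ell_\nu^2\|H_Q\|$ on $3Q$. So Lemma \ref{compare}(a) gives $K_j(Q)\lesssim T_j(Q)$.

If $\nu<\nu_*$, then Lemma \ref{compare}(b) applies to $w_{\ell_{\nu+1}}$ and $w_{\ell_{\nu+2}}$, with
\[
L=\ell_\nu,\qquad\ell=\ell_{\nu+2},\qquad h=\|H_Q\|,\qquad\mu=\mu_\nu,\qquad\tau\lesssim\lambda_\nu^{-1}.
\]
Since $\sum_{Q'}\chi_{Q'}\le\chi_Q$ and the integrands are nonnegative,
\[
\sum_{Q'}K_j(Q')\le\int\chi_Q\tilde A_j[\nabla^2w_{\ell_{\nu+2}}]\le K_j(Q)+C\lambda_\nu^{-1/2}T_j(Q).
\]
H\"older's inequality, the subadditivity of $s\mapsto s^{p_j/P}$, and $K_j\lesssim T_j$ then give
\[
\sum_{Q'}K(Q')\le K(Q)+C\lambda_\nu^{-q/2}T(Q).
\]
If $Q$ is active, it is not eccentric, so $T(Q)\lesssim\kappa_\nu^nG(Q)$ by \eqref{factor}. Thus
\begin{equation}\label{monotone}
\sum_{Q'}K(Q')\le K(Q)+C\lambda_\nu^{-q/4}G(Q)\qquad\text{for active }Q.
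\end{equation}

Let $\mathcal K_\nu$ be the sum of $K$ over the reached cubes of generation $\nu$ and the terminal cubes of earlier generations. Let $\mathcal G_\nu$ be the sum of $G$ over the reached cubes of generation $\nu$. Since $\|H_{Q_0}\|\lesssim1$, \eqref{normal} gives $\mathcal K_0+\mathcal G_0\lesssim T(Q_0)\lesssim|Q_0|$. By \eqref{GK} and \eqref{monotone},
\[
\mathcal G_{\nu+1}\lesssim\mathcal K_\nu,\qquad\mathcal K_{\nu+1}\le\mathcal K_\nu+C\lambda_\nu^{-q/4}\mathcal G_\nu.
\]
Hence $\max(|Q_0|,\mathcal K_0,\ldots,\mathcal K_\nu)$ grows by a factor of at most $1+C\lambda_\nu^{-q/4}$ when $\nu$ increases by one. By \eqref{sum},
\begin{equation}\label{budget}
\sum_{Q\text{ terminal}}K(Q)\lesssim|Q_0|,\qquad\mathcal G_\nu\lesssim|Q_0|\quad\text{for every }\nu.
\end{equation}

In view of \eqref{sum} and \eqref{budget}, the goal \eqref{goal} follows once it is shown that every terminal cube $Q$ of generation $\nu$ satisfies
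\begin{equation}\label{terminal}
Z(Q)\lesssim K(Q)+m_\nu^C\lambda_\nu^{-c}\,G(Q)
\end{equation}
for some fixed $C,c>0$.

\medskip\noindent\textbf{Step 4: Terminal cubes outside $\mathcal S$.}
Such a cube is eccentric and not degenerate. Let $h_1\le\cdots\le h_n$ be the eigenvalues of $H_Q$, let its eigenframe $O$ lie in $\U$, and choose $i$ with $h_{i+1}/h_i\ge\kappa_\nu^{1/n}$.

If $d_i>0$, then the last product in \eqref{lower} is at least $\kappa_\nu^{c}$, because the $d_i$ take only finitely many values.

If $d_i=0$, then $(\U,O,i)$ is a splitting, and \eqref{degenerate} fails for some $j$. Every $J\in\N_j$ has $h_J\ge\kappa_\nu^{1/n}h_{I_j}$. By \eqref{eigen}, the bound \eqref{factor} for this $j$ improves by the factor $\kappa_\nu^{1/n}\delta_\nu=\kappa_\nu^{1/(2n)}$.

In either case, \eqref{lossy} holds with an additional factor $\kappa_\nu^{-c}$ on the right. Lemma \ref{crude}(b) gives $\J(Q)\lesssim m_\nu^CF(Q)$, and \eqref{terminal} follows.

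\medskip\noindent\textbf{Step 5: Terminal cubes in $\mathcal S$.}
If $\nu=\nu_*$, then the children of $Q$ have bounded size, so $\J(Q')\lesssim F(Q')$ by \eqref{tempered}. Then $Z(Q)\lesssim K(Q)$ by \eqref{sharp} and \eqref{GK}.

Otherwise $Q$ is degenerate. Fix a splitting satisfying \eqref{degenerate}, and write $\delta:=\delta_\nu$. The first claim is that there is a system $\C'$, for which \eqref{IC} is already known, such that
\begin{equation}\label{new}
\rho_j^{\C'}(3Q)\lesssim\delta^{1/2}\tilde\rho_j(3Q)\qquad\text{for every }j.
\end{equation}

Define a system $\C^*$ by $C_0^*:=Y_0$ and $C^*_{s+1}:=Y\otimes C_s$ for $s<r$. If $Y\ne0$, then every set $I\cup\{l\}$ occurring in the definition of $Y$ has the form $J\cup\{a\}$ with $J\in\N$. So \eqref{diagonal} gives
\[
\rho^{\C^*}\le\sum_{J\in\N}A^\C(e_J,e_J).
\]
This is the point of including the multivectors $\iota_{e_a}\D\varphi$ in the stress. Together with \eqref{degenerate} and \eqref{normal}, it gives
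\begin{equation}\label{both}
(\rho_j^\C+\rho_j^{\C^*})(3Q)\lesssim\delta\,\tilde\rho_j(3Q).
\end{equation}
There are now two cases.
\begin{itemize}
\item Some unit vector in some $C^*_{j,s}$ has distance at least $\delta^{1/4}$ from $C_{j,s}$. Adjoin it to $C_{j,s}$ to form $\C'$. Then $\dim\C'>\dim\C$, so \eqref{IC} holds for $\C'$. Orthogonalizing the new vector shows that $\rho^{\C'}\lesssim\delta^{-1/2}(\rho^\C+\rho^{\C^*})$, and \eqref{both} gives \eqref{new}.
\item Every unit vector in every $C^*_{j,s}$ lies within $\delta^{1/4}$ of $C_{j,s}$. Then every unit vector of $Y^{\otimes s}\otimes Y_0$ lies within $(s+1)\delta^{1/4}$ of $C_s$. Indeed, this holds for $s=0$. If it holds for $s$, then the unit vectors of $Y^{\otimes(s+1)}\otimes Y_0$ lie within $(s+1)\delta^{1/4}$ of the unit ball of $Y\otimes C_s=C^*_{s+1}$, so it holds for $s+1$. It follows that $\rho^{\C^\flat}\lesssim\rho^\C+\delta^{1/2}\rho$. So \eqref{new} holds with $\C':=\C^\flat$, and Lemma \ref{flat} supplies \eqref{IC}.
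\end{itemize}
This proves the claim.

Let $R'$ be the largest power of two with $(R')^M\le\delta^{-1/4}$. If $m_*$ is large, then $2\le R'\le\ell_{\nu+1}^{1/2}$ and $\log R'\gtrsim\log\ell_\nu$. Put
\[
\rho_j'':=(R')^M\rho_j^{\C'},\qquad\rho_j':=\rho_j+\rho_j''.
\]
These functions are densities of inputs, and so is $\rho_j'*\gamma_{R'}$, which is essentially constant at scale $R'$. Partition a child $Q'$ into cubes of side $R'$ and apply \eqref{IC} for $\C'$ on each of them. Then Lemma \ref{crude}(b), with $\ell=R'$, gives
\begin{equation}\label{descend}
\begin{split}
\J(Q')\lesssim\int_{Q'}\prod_j(\rho_j'*\gamma_{R'})^{p_j}&\lesssim|Q'|\prod_j\ang{\rho_j'*\gamma_{R'}}_{2Q'}^{p_j}\\
&\lesssim|Q'|\prod_j\ang{\rho_j'}_{3Q'}^{p_j}.
\end{split}
\end{equation}
The last step uses \eqref{tempered} and the bound $\int_{|y|>\ell_{\nu+1}/2}(1+|y|)^{n+1}\gamma_{R'}(y)\,dy\lesssim1$.

Consequently $\J(Q')\lesssim F(Q')+B(Q')$, where
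\[
B(Q'):=\sum_{j=1}^m|Q'|\,\ang{\rho_j''}_{3Q'}^{p_j}\prod_{j'\ne j}\ang{\rho_{j'}'}_{3Q'}^{p_{j'}}.
\]
By \eqref{new}, $\rho_j''(3Q)\lesssim\delta^{1/4}\tilde\rho_j(3Q)$. So Lemma \ref{crude}(a) gives $\sum_{Q'}B(Q')\lesssim\delta^cF(Q)$. H\"older's inequality now yields
\[
Z(Q)=\sum_{Q'}Z(Q')\lesssim\sum_{Q'}\psi(Q')^{1-1/P}F(Q')^{1/P}+\delta^{c/P}\psi(Q)^{1-1/P}F(Q)^{1/P}.
\]
The first term is $O(K(Q))$ by \eqref{sharp} and \eqref{GK}. The second is $O(m_\nu^2\delta^{c/P}G(Q))$ by \eqref{lossy}. This proves \eqref{terminal} in the last remaining case, and with it Theorem \ref{constrained}.\qed

\subsection{Proof of Theorem \ref{main}: Sufficiency}

By Plancherel's theorem, the integral of $|E_jf_j|^2$ over any translate of $N_j^\perp$ equals $C\|f_j\|_2^2$. The same is then true of $\rho_j$, so
\[
\rho_j*\gamma_R\lesssim R^{-n_j}\|f_j\|_2^2.
\]
Also $|E_jf_j|^2\lesssim\rho_j$ by Proposition \ref{mult}. Theorem \ref{constrained} with $\C=0$, together with \eqref{scaling}, gives
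\[
\int_Q\prod_j|E_jf_j|^{2p_j}\lesssim\prod_j\|f_j\|_2^{2p_j}
\]
uniformly over cubes $Q$ of side $R=2^a$. Letting $R\to\infty$ proves Theorem \ref{families} in dimension $n$ and closes the induction on $n$. Taking $\Theta$ to be a point gives the sufficiency of \eqref{dimension} in Theorem \ref{main}.\qed

\section{Applications}\label{applications}

In this section the $\Sigma_j$ are real-analytic immersions of open sets, and $f_j$ is supported in a fixed compact subset $K_j$ of the domain of $\Sigma_j$.

\begin{corollary}\label{compact}
Suppose that the maps $(D\Sigma_j(t_j))^T$ satisfy \eqref{scaling} and \eqref{dimension} for every $(t_1,\ldots,t_m)\in K_1\times\cdots\times K_m$. Then \eqref{FBL} holds.
\end{corollary}

\begin{proof}
Each tuple has a product neighborhood on which Theorem \ref{main} applies. Partition each $K_j$ into finitely many pieces, so small that every product of pieces lies in one of finitely many such neighborhoods. Then sum the resulting inequalities.
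\end{proof}

\begin{corollary}[Transversal submanifolds]\label{transversal}
Let $m\ge2$. Suppose that for every choice of points $t_j\in K_j$, the normal spaces of the $\Sigma_j$ at these points are linearly independent. Then
\[
\Big\|\prod_{j=1}^mE_jf_j\Big\|_{L^{2/(m-1)}(\R^n)}\le C\prod_{j=1}^m\|f_j\|_2.
\]
\end{corollary}

\begin{proof}
As in Corollary \ref{compact}, it is enough to work near one tuple of points. Let $N_j$ be the normal spaces there and put $V_0:=N_1\oplus\cdots\oplus N_m$. With $p_j=1/(m-1)$ one has $P-1=p_j$. So \eqref{kernel} reads $\sum_j\dim(V\cap N_j)\le\dim V$, which is true, with equality for $V=V_0$.

Write $x=(y,z)\in V_0\times V_0^\perp$. Each tangent space contains $V_0^\perp$. Hence each submanifold can be parametrized as $(\Sigma_j'(t,\zeta),\zeta)$, where $\zeta\in V_0^\perp$ and $\Sigma_j'$ is an analytic family in $V_0$ with normal space $N_j$ at the base point. The H\"older and Bernstein inequalities in $z$ give
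\[
\int\prod_j|E_jf_j(y,z)|^{2/(m-1)}dz\lesssim\prod_j\|E_jf_j(y,\cdot)\|_{L^2(V_0^\perp)}^{2/(m-1)}.
\]
By Plancherel's theorem, each norm on the right is the modulus of the extension of an input for $\Sigma_j'$, with $\theta=\sigma=\zeta$. Apply Theorem \ref{families} in $V_0$.
\end{proof}

For hypersurfaces, Corollary \ref{transversal} is the endpoint of the conjecture of \cite{BCT} in the analytic case. It covers spheres, paraboloids, and truncated cones. In higher codimension it is the oscillatory counterpart of Zhang's Kakeya theorem for transversal families of planes \cite{Zhang}.

\begin{corollary}[Loomis-Whitney patterns]
Fix $1\le d\le n$. For each $d$-element set $J\subset\{1,\ldots,n\}$, let $\Sigma_J$ be a real-analytic $d$-dimensional submanifold whose tangent space at a base point is the coordinate plane $\R^J$. If each $f_J$ is supported sufficiently near that point, then
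\[
\Big\|\prod_JE_Jf_J\Big\|_{L^{2/\binom{n-1}{d-1}}(\R^n)}\le C\prod_J\|f_J\|_2.
\]
\end{corollary}

\begin{proof}
Take $p_J=\binom{n-1}{d-1}^{-1}$. The orthogonal projections $\Pi_J$ onto $\R^J$ satisfy $\sum_Jp_J\Pi_J=\mathrm{Id}$, and taking traces gives \eqref{scaling}. If $\Pi_V$ is the orthogonal projection onto $V$, then
\[
\dim V=\sum_Jp_J\tr(\Pi_J\Pi_V)\le\sum_Jp_J\dim\Pi_JV.
\]
So Theorem \ref{main} applies.
\end{proof}

In the last two corollaries there are typically many critical subspaces, and they can cut the normal spaces into proper nonzero pieces.

\section{Proof of Theorem \ref{main}: Necessity}\label{necessity}

This direction is a standard rescaling argument. Assume \eqref{FBL}, let $g_j\in C_c^\infty(\R^{n_j})$, and take $f_j(t):=\lambda^{n_j/2}g_j(\lambda t)$. For large $\lambda$ these functions have the required supports, and $\|f_j\|_2=\|g_j\|_2$. As $\lambda\to\infty$,
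\[
\lambda^{n_j/2}|E_jf_j(\lambda x)|=\Big|\int e^{ix\cdot\lambda(\Sigma_j(t/\lambda)-\Sigma_j(0))}g_j(t)\,dt\Big|\longrightarrow\Big|\int e^{iL_jx\cdot t}g_j(t)\,dt\Big|.
\]
After the change of variables $x\mapsto\lambda x$ in \eqref{FBL}, the powers of $\lambda$ cancel by \eqref{scaling}. Fatou's lemma and Plancherel's theorem then give \eqref{BL} for the functions $|\check g_j|^2$. Such functions are dense among the nonnegative integrable functions, so \eqref{BL} holds in general, again by Fatou's lemma. Condition \eqref{dimension} follows from \cite{BCCT}.\qed

\section{Appendix}

\begin{lemma}\label{noether}
Let $g(\zeta,\varsigma)$ be a real-analytic function near the origin. There are an integer $r$ and real-analytic functions $c_\alpha$ such that, near the origin,
\[
g(\zeta,\varsigma)-g(0,\varsigma)=\sum_{1\le|\alpha|\le r+1}c_\alpha(\zeta,\varsigma)\,\partial_\zeta^\alpha g(\zeta,\varsigma).
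\]
\end{lemma}

\begin{proof}
The ring of convergent power series in $(\zeta,\varsigma)$ is a Noetherian local ring. Let $\mathfrak m$ be its maximal ideal. The ideal $\mathfrak a$ generated by all $\partial_\zeta^\alpha g$ with $|\alpha|\ge1$ is generated by finitely many of them. For each $N$, Taylor's formula gives
\[
g(0,\varsigma)-g(\zeta,\varsigma)-\sum_{1\le|\alpha|<N}\frac{(-\zeta)^\alpha}{\alpha!}\,\partial_\zeta^\alpha g(\zeta,\varsigma)\in\mathfrak m^N.
\]
So $g(\zeta,\varsigma)-g(0,\varsigma)$ belongs to $\bigcap_N(\mathfrak a+\mathfrak m^N)$, which equals $\mathfrak a$ by Krull's intersection theorem.
\end{proof}

\begin{lemma}\label{convex}
Let $Q$ be a cube of side $L$.
\begin{enumerate}
\item[(a)] Let $\psi$ be a measurable function on $Q$ which is bounded above and below by positive constants. There is a convex function $w$ on $\R^n$ with $|\nabla w|\le C_n\psi(Q)^{1/n}$ such that $\det H_{Q'}\ge\inf_{Q'}\psi$ for every cube $Q'\subset Q$.
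\item[(b)] Every convex function $w$ on $\R^n$ satisfies $|w|+L|\nabla w|\le C_nL^2\|H_Q\|$ on $3Q$ after subtraction of an affine function.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Brenier's theorem \cite{Brenier}, there is a convex function $w$ whose gradient pushes $\psi\,dx$ forward to Lebesgue measure on the ball of volume $\psi(Q)$ centered at the origin. Taking the supremum of its supporting planes over interior points of $Q$ extends $w$ to $\R^n$, with gradient in the closure of that ball. By McCann's change of variables theorem \cite{McCann}, the density $H$ of the absolutely continuous part of $\nabla^2w$ satisfies $\det H=\psi$ almost everywhere on $Q$. The singular part is positive semidefinite, so $H_{Q'}\ge\ang{H}_{Q'}$. The conclusion follows from the monotonicity and concavity of $\det^{1/n}$ on positive semidefinite matrices.

(b) Two applications of the Poincar\'e inequality show that, after subtraction of an affine function, $\ang{|w|}_{8Q}\le C_nL^2\|H_Q\|$. For a convex function, $|w|$ and $L|\nabla w|$ are bounded on $3Q$ by $C_n\ang{|w|}_{8Q}$; see \cite[Section 6.3]{EG}.
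\end{proof}

\begin{thebibliography}{99}
\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling, and T. C. Flock, \emph{On the nonlinear Brascamp-Lieb inequality}, Duke Math. J. \textbf{169} (2020), 3291--3338.
\bibitem{BBFL} J. Bennett, N. Bez, T. C. Flock, and S. Lee, \emph{Stability of the Brascamp-Lieb constant and applications}, Amer. J. Math. \textbf{140} (2018), 543--569.
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ, and T. Tao, \emph{The Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.
\bibitem{BCT} J. Bennett, A. Carbery, and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.
\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.
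\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. \textbf{44} (1991), 375--417.
\bibitem{CLL} E. A. Carlen, E. H. Lieb, and M. Loss, \emph{A sharp analog of Young's inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. \textbf{14} (2004), 487--520.
\bibitem{CLN} S. S. Chern, H. I. Levine, and L. Nirenberg, \emph{Intrinsic norms on a complex manifold}, in Global Analysis (Papers in Honor of K. Kodaira), Univ. Tokyo Press, 1969, 119--139.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{Gressman} P. T. Gressman, \emph{Testing conditions for multilinear Radon-Brascamp-Lieb inequalities}, arXiv:2201.12201.
\bibitem{Guth} L. Guth, \emph{The endpoint case of the Bennett-Carbery-Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.
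\bibitem{McCann} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997), 153--179.
\bibitem{NTV} F. Nazarov, S. Treil, and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003), 151--239.
\bibitem{Serre} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.
\bibitem{Tao} T. Tao, \emph{Sharp bounds for multilinear curved Kakeya, restriction and oscillatory integral estimates away from the endpoint}, Mathematika \textbf{66} (2020), 517--576.
\bibitem{Wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
\bibitem{Zhang} R. Zhang, \emph{The endpoint perturbed Brascamp-Lieb inequalities with examples}, Anal. PDE \textbf{11} (2018), 555--581.
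\end{thebibliography}

\end{document}
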